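\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\Oo{\mathcal O}
\def\XX{\mathcal X}\def\YY{\mathcal Y}\def\cA{\mathcal A}\def\KK{\mathcal K}
\def\eps{\varepsilon}\def\ba{\mathbf a}\def\bz{\mathbf z}
\def\bT{\mathbf T}\def\bM{\mathbf M}\def\mm{\mathfrak m}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cond}{cond}\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Tr}{Tr}

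\begin{document}
\title[Non-vanishing of twists of fixed order]{A positive proportion of non-vanishing twists of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and $d\geq3$ an integer. We prove that $L(E,\chi,1)\neq0$ for a positive proportion of the Dirichlet characters $\chi$ of order $d$, provided that $d$ has a prime factor $p\geq5$ of good ordinary reduction with $E[p]$ irreducible. The order $d$ may be composite and the rank of $E$ is arbitrary. For any prime $p|d$ with $E[p]$ absolutely irreducible, the same holds if $E$ has complex multiplication, or if $d$ is a power of $p$ and one non-vanishing twist exists. This covers the quartic twists of every curve with surjective mod $2$ representation. In these cases the lower bound $X/(\log X)^{1-\alpha}$ of Kriz and Nordentoft is thus replaced by the true order of magnitude.
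\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $E/\Q$ be an elliptic curve and let $\chi$ be a Dirichlet character, cutting out the cyclic field $K$. The Birch and Swinnerton-Dyer Conjecture predicts that $\chi$ occurs in $E(K)\otimes\mathbb C$ exactly when $L(E,\chi,1)=0$. We study how often this happens in the set $\KK_d(X)$ of primitive characters of order $d$ and conductor at most $X$. This set has $(c_d+o(1))X(\log X)^{\sigma_0(d)-2}$ elements, where $\sigma_0(d)$ is the number of divisors of $d$ \cite[Corollary 5.8]{KN}. Put
$$N_d(X):=\#\{\chi\in\KK_d(X):L(E,\chi,1)\neq0\}.$$
For $d\geq3$ one expects $N_d(X)\sim\#\KK_d(X)$, following David--Fearnley--Kisilevsky \cite{DFK}. Using their horizontal $p$-adic $L$-functions, Kriz and Nordentoft \cite[Theorem 1.1]{KN} proved that
\begin{equation}\label{eq:KN}
N_d(X)\gg X/(\log X)^{1-\alpha}\quad\text{for some }\alpha>0
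\end{equation}
in three cases: $d\equiv2\bmod4$ and $d\geq6$; $d$ is even and $E[2]$ is irreducible; $d$ is odd, $L(E,1)\neq0$ and $E[p]$ is irreducible for some $p|d$. Their $\alpha$ is smaller than the largest exponent in the factorization of $d$. So the right-hand side of \eqref{eq:KN} is $o(X)$ for squarefree $d$, and for every $d$ it falls short of $\#\KK_d(X)$ by a power of $\log X$. The purpose of this paper is to remove this loss.

\subsection{Non-vanishing Results}
Our results require $E[p]$ to be absolutely irreducible for one prime $p|d$. For odd $p$ this is the same as irreducibility, and for $p=2$ it means that the mod $2$ representation is surjective.

\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve, let $d\geq3$, and let $p|d$ be a prime such that $E[p]$ is absolutely irreducible. Assume one of the following:
\begin{itemize}
\item[(i)] $p\geq5$ and $E$ has good ordinary reduction at $p$.
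\item[(ii)] $E$ has complex multiplication.
\item[(iii)] $d$ is a power of $p$, and either $p=2$ or $L(E,1)\neq0$.
\end{itemize}
Then $L(E,\chi,1)\neq0$ for a positive proportion of the characters of order $d$, that is,
$$N_d(X)\gg_{E,d}X(\log X)^{\sigma_0(d)-2},\quad\text{as }X\to\infty.$$
\end{theorem}

Outside these cases, a single non-vanishing twist still yields an exponent beyond the reach of \eqref{eq:KN}, with no condition on the reduction at $p$.

\begin{theorem}\label{thm:seed}
Let $E/\Q$ be an elliptic curve, let $d\geq3$, and let $p^m\|d$ with $m\geq1$ and $E[p]$ absolutely irreducible. Assume that $L(E,\eta_1,1)\neq0$ for some Dirichlet character $\eta_1$ with $\eta_1^d=1$, which is automatic for even $d$. Then
$$N_d(X)\gg_{E,d}X(\log X)^{m-1},\quad\text{as }X\to\infty.$$
\end{theorem}

On the algebraic side irreducibility suffices. Write $\Sel(\chi):=H^1_f(\Q,V_pE\otimes\chi)$ for the Bloch--Kato Selmer group. If it vanishes, then $\chi$ does not occur in $E(K)\otimes\mathbb C$.

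\begin{theorem}\label{thm:selmer}
Let $E/\Q$ be an elliptic curve, let $d\geq3$, and let $p|d$ with $E[p]$ absolutely irreducible. Then $\Sel(\chi)=0$ for a positive proportion of the characters $\chi$ of order $d$.
\end{theorem}

Theorem \ref{thm:main} gives the following sharp form of \cite[Corollary 1.5]{KN}.

\begin{corollary}\label{cor:most}
Let $E/\Q$ be any elliptic curve. For $100\%$ of integers $d$ we have $N_d(X)\asymp_{E,d}\#\KK_d(X)$.
\end{corollary}

\begin{remark}
We do not prove that the proportion is $100\%$. For $d=6$ and $E$ without complex multiplication we obtain $N_6(X)\gg X$, while the family has size $X(\log X)^2$. If no $E[p]$ with $p|d$ is absolutely irreducible, we do not improve on \cite{KN}.
\end{remark}

\subsection{Method of Proof}
In \cite{KN} only the $p$-power order part of $\chi$ varies, and it may ramify only at \emph{orderly} primes, whose Frobenius has no fixed vector in the residual representation. Both restrictions cost powers of $\log X$. We instead take $\chi=\chi_0\psi$, where $\chi_0$ is an essentially arbitrary character of order $d$ and conductor at most $X^\delta$, and $\psi$ has $p$-power order and large orderly prime conductor. Such characters have positive density. The group $\Sel(\chi_0\psi)$ is the kernel of a square matrix whose leading $p$-adic digit is a function of the Frobenius element attached to $\psi$ (Proposition \ref{prop:variation}). The matrix may be large, and the field governing it is out of range of the Chebotarev Density Theorem. However, the condition that a \emph{given} vector lies in the kernel is governed by an abelian extension of a field of bounded degree. Summing over vectors shows that the leading digit is invertible for at least a quarter of all $\psi$. In cases (i) and (ii), known results on main conjectures then give $L(E,\chi,1)\neq0$.

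For Theorem \ref{thm:seed} we use no converse theorem. We show that the ratio of Kato's class to the minors of a Selmer matrix is, modulo any power of $p$, a polynomial function of $\chi$ of bounded degree. This holds in all horizontal directions, orderly or not (Proposition \ref{prop:kato}). One non-vanishing twist then makes the ratio non-zero on a set of positive density. To meet this set, we show that the Selmer group vanishes with probability close to one on a suitable family (Theorem \ref{thm:constrained}).

\subsection{Previous Results}
For prime $d$, bounds of the shape \eqref{eq:KN} go back to Fearnley--Kisilevsky--Kuwata \cite{FKK}. Fischer--Nordentoft \cite{FN} have extended \cite{KN} to simultaneous non-vanishing and general abelian extensions, again losing a power of $\log X$. For $d=2$, Goldfeld's density conjecture has been announced by OpenAI \cite{OA}; the rank zero half is proved by Burungale--Tian \cite{BT2}, building on the work of Smith. Rank stability in cyclic extensions of prime power degree was studied by Mazur--Rubin \cite{MR}. For prime $d$, Smith \cite{Sm2} obtains, under technical conditions, distribution results much finer than Theorem \ref{thm:selmer}. We know of no earlier positive proportion result for composite $d$.

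Several ideas below are borrowed. Orderly primes are used as in \cite{MR,KN}. Proposition \ref{prop:variation} is a variant of the formulas for the variation of the Cassels--Tate pairing under quadratic twist due to Smith \cite{Sm1} and Morgan \cite{Mo}. The use of high-dimensional boxes of twists, and the counting principle in Lemma \ref{lem:random}, come from Smith's method \cite{Sm2}. Interpolating Kato's classes across a family of twists is central to \cite{OA,BT2}. The base change argument in Proposition \ref{prop:converse} is that of Wan \cite{Wa} and Burungale--Castella--Skinner \cite{BCS}.

\subsubsection{Notation}
Throughout, $E$ has conductor $N$, $d=p^md'\geq3$ with $m\geq1$ and $p\nmid d'$, and $E[p]$ is absolutely irreducible. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$ and view Dirichlet characters as characters of $G_\Q$. We write $G_v$ for a decomposition group at $v$. Let $\zeta$ be a primitive $p^m$th root of unity, and put
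$$\Oo=\Z_p[\mu_d],\quad\pi=\zeta-1,\quad\bar\pi=\zeta^{-1}-1,\quad\F=\Oo/\pi,\quad q=\#\F.$$
We put $e=2$ if $d$ is a power of two, and $e=1$ otherwise. Then $\zeta^e-1$ generates $\pi^e\Oo$. Implied constants may depend on $E$ and $d$.

\section{Horizontal Measures and Polynomial Maps}
This section contains the combinatorial input for Theorem \ref{thm:seed}. It is not needed for case (i) of Theorem \ref{thm:main}.

\subsection{Recurrence}
For a function $P$ on a multiplicative abelian group $\XX$, put $\partial_\psi P(\chi)=P(\chi\psi)-P(\chi)$. We call $P$ a \emph{polynomial map of degree $\leq D$} if all its $(D+1)$-fold differences vanish. The basic examples come from measures. Evaluate an element of a group ring on characters with values in $\langle\xi\rangle$, for a root of unity $\xi$. Then its $j$-fold differences are divisible by $(\xi-1)^j$. Below, $\cA$ is a finite abelian $p$-group and $\psi_I=\prod_{i\in I}\psi_i$.

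\begin{lemma}\label{lem:ramsey}
Given $D$ and $\cA$, there are integers $2\leq r\leq s$ with the following property. For every polynomial map $P:\XX\to\cA$ of degree $\leq D$ and all $\chi,\psi_1,\dots,\psi_s\in\XX$, there is a set $I$ of exactly $r$ indices with $P(\chi\psi_I)=P(\chi)$. In particular, if $\psi_1,\dots,\psi_r$ are independent and identically distributed, then $P(\psi_1\cdots\psi_r)=P(1)$ with probability at least $\binom sr^{-1}$.
\end{lemma}
\begin{proof}
Let $r$ be a power of $p$ so large that $\binom rj$ kills $\cA$ for $1\leq j\leq D$. We have $P(\chi\psi_I)=\sum_{J\subset I,|J|\leq D}\partial_JP(\chi)$, where $\partial_J=\prod_{i\in J}\partial_{\psi_i}$. For $s$ large, Ramsey's theorem gives $I$ of size $r$ on whose subsets $\partial_JP(\chi)$ depends only on $|J|$. This proves the first claim, and the second follows by symmetry.
\end{proof}

To count by conductor we need a version in which only the total size is prescribed.

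\begin{lemma}\label{lem:top}
Let $\YY$ be a set of characters of bounded order and prime conductor, with counting function asymptotic to a positive multiple of $x/\log x$. Given $D$ and $\cA$, there are $\nu\geq2$ and $c_1>0$ such that the following holds for large $x$. Let $P$ be an $\cA$-valued polynomial map of degree $\leq D$ on a group containing the elements of $\YY$ of conductor $\leq x$. Then at least $c_1x/\log x$ tuples $(\psi_1,\dots,\psi_\nu)\in\YY^\nu$ satisfy $P(\psi_1\cdots\psi_\nu)=P(1)$ and have distinct conductors, each at least $x^{c_1}$, with product at most $x$.
\end{lemma}
\begin{proof}
Take $r,s$ from Lemma \ref{lem:ramsey}, put $\nu=rs$, and let $U$ be the largest multiple of $r$ with $2^U\leq x$. Say that $\psi$ has \emph{size} $u$ if $2^{u-1}<\cond\psi\leq2^u$. There are $\asymp2^u/u$ elements of $\YY$ of size $u$.

Form a random $r\times s$ array with independent rows. For each row choose uniformly $s$ integers $\geq U/2\nu$ with sum $U/r$, and then uniform elements of $\YY$ of these sizes. With probability $\gg1$ the product $\chi$ of all entries satisfies $P(\chi)=P(1)$. Next choose a substitute for each column: take uniformly $r$ integers $\geq U/4\nu$ with the same sum as the sizes in that column, and then uniform elements of these sizes. By Lemma \ref{lem:ramsey}, substituting some $r$ of the columns does not change the value of $P$. So there is a fixed set of $r$ columns for which the substituted array gives the value $P(1)$ with probability $\gg1$.

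The sizes in the substituted array determine the original sizes, except for an $r\times r$ block with known row and column sums. Hence a given array of sizes occurs with probability
$$\ll U^{(r-1)^2}\cdot U^{-r(s-1)}\cdot U^{-r(r-1)}=U^{1-\nu},$$
and a given array of characters with probability $\ll U^{1-\nu}U^\nu2^{-U}\ll(\log x)/x$. Thus $\gg x/\log x$ arrays give the value $P(1)$. The number of those with a repeated conductor is smaller by a power of $x$.
\end{proof}

\subsection{Random Measures on Boxes}
For a product of finite sets $Z=Z_1\times\dots\times Z_k$, let $R_Z$ be the $\Oo$-span of the functions $\pi^{|J|}f$, where $J\subset\{1,\dots,k\}$ and $f:Z\to\Oo$ depends only on the coordinates in $J$. This is a local ring with residue field $\F$, and it contains $\pi^kf$ for every $f$. Its maximal ideal $\mm$ is generated by the functions $\pi1_\psi$ for $\psi\in Z_i$, where $1_\psi$ indicates that the $i$th coordinate is $\psi$.

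Let $R=R_Z$, where all $Z_i$ have $B$ elements. For $S\in M_\rho(R/\pi^e)$, let $\sing(S)$ be the maximum, over all lifts $\tilde S\in M_\rho(R)$, of the proportion of $\chi\in Z$ with $\det\tilde S(\chi)=0$. Call a subgroup $W\leq M_\rho(R/\pi^e)$ \emph{ample} if for every non-zero row vector $v'$ and column vector $v$ over $\F$ there are $w_1,w_2\in M_\rho(R)$ such that:
\begin{itemize}
\item[(a)] $W$ contains $f\cdot(\pi^jw_1-\bar\pi^jw_2)$ whenever $j\leq k$ and $f:Z\to\{0,1\}$ depends only on the first $j$ coordinates;
\item[(b)] modulo $\mm$ we have $v'(w_1-w_2)v\neq0$ if $e=1$, and $v'w_2v\neq0$ if $e=2$.
\end{itemize}

\begin{lemma}\label{lem:random}
The average of $\sing$ over a coset of an ample subgroup is at most $O_\rho(1/k)+o(1)$ as $B\to\infty$, uniformly in the subgroup and the coset.
\end{lemma}
\begin{proof}
Fix a pair $(w_1,w_2)$ for each $(v,v')$, and a maximizing lift $\tilde S$ for each $S$. Take $S$ uniform in the coset and $\chi$ uniform in $Z$. Let $p_j$ be the probability that $\tilde S(\chi)$ has an elementary divisor $\pi^i$ with $|i-j|\leq3$. Since $\sum_jp_j\leq7\rho$, we can fix an even $j$ with $2\leq j<k$ and $p_j\ll\rho/k$.

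Let $l\in\{j,j+1\}$ and $w=w_1-(\bar\pi/\pi)^lw_2$ for one of our pairs. Let $\mathcal E_l\subset M_\rho(\Oo)$ be the set of matrices having an elementary divisor $\pi^i$ with $l\leq i<l+e$. This is a condition modulo $\pi^{l+e}$. We claim that
\begin{equation}\label{eq:flip}
\mathbb P\big(\tilde S(\chi)\pm\pi^lw(\chi)\in\mathcal E_l\text{ for both signs}\big)\leq p_j+o(1).
\end{equation}
By (a) we may sample $S$ as $S_0+\pi^lfw$, where $S_0$ is a lift of a uniform element of the coset, and $f$ is an independent uniform $\{0,1\}$-valued function of the first $l$ coordinates. Condition on $S_0$ and on the last $k-l$ coordinates of $\chi$, which leaves a slice of $B^l$ points. We have $\tilde S=S_{f,\Gamma}:=S_0+\pi^lfw+\pi^e\Gamma$ for some $\Gamma\in M_\rho(R)$ depending on $f$. Modulo $\pi^l$, the restriction of $\Gamma$ to the slice is a sum of functions of fewer than $l$ coordinates. So there are only $\exp(O(B^{l-1}))$ possibilities for it. For each fixed $\Gamma$ the variables
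$$1_{\mathcal E_l}(S_{1-f,\Gamma}(\chi))-1_{\mathcal E_l}(S_{f,\Gamma}(\chi))$$
are independent with mean zero. By Hoeffding's inequality their average over the slice exceeds $\eps$ with probability at most $\exp(-\eps^2B^l/2)$. Since $S_{1-f,\Gamma}(\chi)=S_{f,\Gamma}(\chi)\pm\pi^lw(\chi)$, a union bound over $\Gamma$ gives \eqref{eq:flip}.

Now suppose that $\tilde S(\chi)$ is singular and has no elementary divisor $\pi^i$ with $|i-j|\leq3$. Take primitive vectors $v,v'$ in its right and left kernels, and the pair attached to their reductions. By (b), $v'w(\chi)v\not\equiv0\bmod\pi^e$ for one of the two values of $l$. Indeed $\bar\pi/\pi=-\zeta^{-1}$, so $l=j$ works if $e=1$. If $e=2$, the two matrices $w$ differ by a unit times $(1+\zeta^{-1})w_2$, and $1+\zeta^{-1}$ is a uniformizer. Put $\tilde S(\chi)$ in Smith form $\diag(S_1,S_2)$, with the exponents in $S_1$ at most $j-4$ and $S_2\equiv0\bmod\pi^{j+4}$. Then the corresponding block $w_{22}$ of $w(\chi)$ is non-zero modulo $\pi^e$. The Schur complement of the first block in $\tilde S(\chi)\pm\pi^lw(\chi)$ is $\pm\pi^lw_{22}$ modulo $\pi^{j+4}$, so both matrices lie in $\mathcal E_l$. Therefore $\tilde S(\chi)$ is singular with probability at most $(1+2q^{2\rho})p_j+o(1)$.
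\end{proof}

\section{Selmer Complexes and Orderly Primes}\label{sec:orderly}
In this section we describe how a Selmer group responds to a twist at an orderly prime. Let $\eta$ be a Dirichlet character of order $d'$ such that
\begin{equation}\label{eq:star}
\text{every non-trivial power of $\eta$ is ramified at some prime not dividing $Np$.}
\end{equation}
Put $M=E[p]\otimes\F(\eta)$ and $M^*=\Hom_\F(M,\F(1))\cong E[p]\otimes\F(\eta^{-1})$. An element of $G_{\Q(\mu_p)}$ is \emph{orderly} if it has no non-zero fixed vector in $M$. A prime $\ell\nmid N\cond\eta$ is \emph{orderly} if $\ell\equiv1\bmod p$ and its Frobenius is orderly. For such a prime $H^i(\Q_\ell,M)=0$ for all $i$, by local duality and the Euler characteristic formula.

\subsection{Group Theoretic Results}
Let $F$ be the compositum of $\Q(E[p])$ with an abelian extension of $\Q$ through which $\eta$ factors. For cohomology classes $a,b$ with values in dual modules on which $G_F$ acts trivially, put
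$$\omega_{a,b}(\sigma,\tau):=\langle a(\sigma),b(\tau)\rangle-\langle a(\tau),b(\sigma)\rangle,\qquad\sigma,\tau\in G_F.$$

\begin{lemma}\label{lem:group}\leavevmode
\begin{itemize}
\item[(a)] The commutator subgroup of $G_\Q$ contains orderly elements, even without \eqref{eq:star}. Restriction to $G_F$ is injective on $H^1(\Q,M)$ and on $H^1(\Q,M^*)$.
\item[(b)] For each finite-dimensional $H\subset H^1(\Q,M)$ there is a subspace $H^\dagger\subset H^1(\Q,M^*)$ with $\dim H^\dagger\leq\dim H$ and the following property. If $a_1,\dots,a_i$ is a basis of $H$ and $b_1,\dots,b_j$ are linearly independent modulo $H^\dagger$, then these classes map $G_F$ onto $M^i\oplus(M^*)^j$.
\item[(c)] Let $e=1$, $a\in H^1(\Q,M)$ and $b\in H^1(\Q,M^*)$. Let $G'\leq G_F$ be normal in $G_\Q$ with $a(G')=M$ and $b(G')=M^*$. Then $\omega_{a,b}$ is not identically zero on $G'$.
\item[(d)] Let $a\in H^1(\Q,M)$ be non-zero and $b_1,\dots,b_h\in H^1(\Q,M^*)$ linearly independent. The vectors $(\omega_{a,b_i}(\sigma,\tau))_i$ generate a subgroup of $\F^h$ of index at most $q$, and at most $q/p$ if $e=1$.
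\end{itemize}
\end{lemma}
\begin{proof}
(a) The commutator subgroup of $\Gal(F/\Q)$ is isomorphic to that of $\Gal(\Q(E[p])/\Q)$. It contains a non-trivial subgroup of order prime to $p$ which is normal in $\Gal(F/\Q)$. Indeed, if $p\nmid[\Q(E[p]):\Q]$ we take all of it. Otherwise the mod $p$ representation is surjective, and we take $\{\pm1\}$ for odd $p$ and the subgroup of order three for $p=2$. The non-trivial elements of this subgroup are semisimple of determinant one, hence orderly. Inflation-restriction now gives $H^1(F/\Q,M)=H^1(F/\Q,M^*)=0$.

(b) By \eqref{eq:star}, the inertia groups away from $Np$ act through scalars which generate $\F$. So $M$ and $M^*$ are simple $\F_p[G_\Q]$-modules with endomorphism ring $\F$. If they are not isomorphic, put $H^\dagger=0$. Otherwise an isomorphism $\phi:M\to M^*$ is semilinear over $\F$, and we put $H^\dagger=\phi_*H$. The image of $G_F$ is a submodule of a semisimple module. If it were proper, a non-zero map to $M$ or $M^*$ would kill it. By (a) this would give a linear relation of the excluded kind.

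(c) The image of $G'$ in $M\oplus M^*$ is everything, or the graph of an isomorphism $\phi$. If $\omega_{a,b}$ vanishes, we are in the second case and $\langle u,\phi v\rangle$ is symmetric in $u,v$. Then $\phi$ is $\F$-linear, and \eqref{eq:star} gives $\eta^2=1$. By Schur's lemma the form is a multiple of the Weil pairing. Its symmetry forces $p=2$, hence $\eta=1$ and $e=2$.

(d) The index is the number of $b$ in the span of the $b_i$ with $\Tr_{\F/\F_p}\omega_{a,b}=0$. As in (c), each such $b$ equals $\phi_*a$ for some $\phi\in\Hom_{\F_p[G_\Q]}(M,M^*)$ with $\Tr\langle u,\phi v\rangle$ symmetric. These $\phi$ form a subgroup of an $\F$-space of dimension at most one. If there are $q$ of them, then $\langle u,\phi v\rangle$ itself is symmetric, and $e=2$ as before.
\end{proof}

\subsection{Selmer Matrices}
Let $\Sigma$ be a finite set of places containing $\infty$ and the primes dividing $Np\cond\eta$. A \emph{family} consists of a complete noetherian local $\Oo$-algebra $R$ with residue field $\F$ and a character $\Psi:G_\Q\to R^\times$ lifting $\eta$. We require that $\Psi$ sends complex conjugation to $\pm1$ and is unramified outside $\Sigma$ and finitely many orderly primes. Put $\bT=T_pE\otimes R(\Psi)$. When $\Psi|_{G_v}$ has finite order and values in $\Oo^\times$, write $\bT=T_v\otimes_\Oo R$ as a $G_v$-module.

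Let $C(R)$ be the Selmer complex \cite[Chapter 6]{Ne} of $\bT$ with local condition $U_\infty=\tau^{\leq1}R\Gamma(\mathbb R,T_\infty)\otimes^{\mathbf L}R$, and with one of the following choices at the finite places $v\in\Sigma$:
\begin{itemize}
\item[(f)] $U_v=H^1_f(\Q_v,T_v)[-1]\otimes^{\mathbf L}R$, assuming that every $\Psi|_{G_v}$ is of the above form;
\item[(rel)] $U_v=R\Gamma(\Q_v,\bT)$.
\end{itemize}
We recall the standard properties. The complex commutes with derived base change, and allowing ramification at further orderly primes does not change it. We have $H^0(U_v)=H^0(\Q_v,\bT)$, so $H^1(C(R))\subset H^1(\Q,\bT)$. As $M$ and $M^*$ have no invariants, Poitou--Tate duality shows that $C(\F)$ has cohomology only in degrees $1$ and $2$. By the Euler characteristic formulas, $C(R)$ is therefore represented by a matrix
$$A:R^h\to R^h\ \text{ in case (f)},\qquad A:R^{h+1}\to R^h\ \text{ in case (rel)},$$
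with entries in the maximal ideal. We call $A$ a \emph{Selmer matrix}. It is unique up to changes of bases, so a Selmer matrix over a quotient of $R$ lifts to one over $R$. In case (f), if $R\to\Oo$ specializes $\Psi$ to a Dirichlet character $\chi$, then $\Sel(\chi)=0$ if and only if $\det A$ specializes to a non-zero element.

\subsection{First Order Variation}\label{sec:variation}
Let $\xi\neq1$ be a root of unity of $p$-power order and put $z=\xi-1$. Let $\YY_\xi$ be the set of characters with the same order as $\xi$ and with orderly prime conductor. Each $\psi\in\YY_\xi$ is the power residue symbol of a unique degree one prime of $\Q(\xi)$. We write $\Fr_\psi$ for the Frobenius of that prime. It lies in the set $\Omega$ of orderly elements of $G_{\Q(\xi)}$, and we give this group its Haar probability measure. By Lemma \ref{lem:group}(a), $\Omega$ is non-empty.

The \emph{type} of a character is the tuple of its restrictions to $G_v$ for $v\in\Sigma$. For $\psi\in\YY_\xi$ unramified at $\Sigma$, the type is given by the values at $\Fr_\psi$ of the Kummer characters $G_{\Q(\xi)}\to\langle\xi\rangle$ of $-1$ and of the primes in $\Sigma$. So we may also speak of the type of an element of $\Omega$.

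Let $(R,\Psi)$ be a family with $R$ flat over $\Z_p[\xi]$, and let $A$ be a Selmer matrix. Put $\bar R=R/z$ and $\bM=\bT/z$. Let $F$ be the field cut out by $E[p]$, $\xi$ and $\Psi\bmod z$, and let $\Sigma'$ consist of $\Sigma$ and the primes ramified in $F$. Let $L$ be a quotient of $\bar R$, which we identify with $L(1)$ over $\Q(\xi)$ by means of $\xi$. Consider
$$a\in H^1(C(\bar R))=\ker(A\bmod z),\qquad\lambda\in\Hom_{\bar R}(H^2(C(\bar R)),L).$$
Restricting $\lambda$ to compactly supported cohomology gives, by Poitou--Tate duality, a class $b_\lambda\in H^1(\Q,\Hom_{\bar R}(\bM,L)(1))$. It is unramified outside $\Sigma'$ and everywhere locally orthogonal to $a$. It vanishes only if $\lambda$ factors through $\bigoplus_vH^2(U_v)$. In particular $\lambda\mapsto b_\lambda$ is injective in case (f).

\begin{proposition}\label{prop:variation}
There are continuous class functions $\beta_{a,\lambda}:\Omega\to L$ with the following properties.
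\begin{itemize}
\item[(a)] Let $\varphi=\prod_i\psi_i^{n_i}$ have trivial type, where the $\psi_i\in\YY_\xi$ are unramified at $\Sigma'$. Then $\Psi\varphi$ has a Selmer matrix $A+zA'$ such that $\lambda(A'a)=\sum_in_i\beta_{a,\lambda}(\Fr_{\psi_i})$ for all $a,\lambda$.
\item[(b)] For $\sigma,\tau\in G_F$ and $g\in\Omega$, the element $[\sigma,\tau]g\in\Omega$ has the same type as $g$, and
$$\beta_{a,\lambda}([\sigma,\tau]g)=\beta_{a,\lambda}(g)\pm\omega_{a,b_\lambda}(\sigma,\tau)$$
with a universal sign.
\end{itemize}
\end{proposition}
\begin{proof}
Choose cocycles representing $a$ and $b=b_\lambda$. The class $a\cup b$ is everywhere locally trivial, and $\Q$ has class number one. Hence $a\cup b=dc$ for an $L(1)$-valued cochain $c$ unramified outside $\Sigma'$. At each orderly prime $\ell$ we have $a|_{G_\ell}=dx_\ell$ for a unique $x_\ell\in\bM$, and $c-x_\ell\cup b$ is a cocycle on $G_\ell$. Adding to $c$ Kummer cocycles of the primes $\ell\in\Sigma'\setminus\Sigma$, we make these local cocycles unramified at all such $\ell$. Up to a universal sign, define
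\begin{equation}\label{eq:beta}
\beta_{a,\lambda}(g)=c(g)-\langle(g-1)^{-1}a(g),b(g)\rangle.
\end{equation}
The group $G_{\Q(\xi)}$ acts on $L\times\bM$ by $g(y,x)=(y+c(g)+\langle x',b(g)\rangle,x')$, where $x'=gx+a(g)$. An orderly $g$ preserves exactly one fibre $L\times\{x\}$, and translates it by \eqref{eq:beta}. So $\beta_{a,\lambda}$ is a class function. The commutator $[\sigma,\tau]$ acts trivially on $\bM$ and is killed by $a$, $b$ and all Kummer characters. Part (b) thus follows from $c(g_1g_2)=c(g_1)+c(g_2)-\langle a(g_1),g_1b(g_2)\rangle$.

For (a), lift $A$ to a Selmer matrix $(A,A+zA')$ of the family $(\Psi,\Psi\varphi)$ over $R\times_{\bar R}R$. Modulo $z$ this ring is $\bar R[\epsilon]/\epsilon^2$ with $\epsilon=(0,z)$. The character becomes $\Psi(1+\epsilon\bar\varphi)$, where $\bar\varphi:G_\Q\to\F_p$ is the logarithm of $\varphi$ to the base $\xi$. So $a\mapsto A'a$ is the connecting map of this first order deformation, which is split at every $v\in\Sigma$. It sends $a$ to the image of the compactly supported class given by $\bar\varphi\cup a$, with local trivializations $0$ at $v\in\Sigma$ and $-\bar\varphi\cup x_\ell$ at the other ramified primes. Since $\bar\varphi\cup a\cup b=-d(\bar\varphi\cup c)$, the cochain description of the duality pairing (as in \cite{MS}) gives
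$$\lambda(A'a)=\pm\sum_{\ell\notin\Sigma}\operatorname{inv}_\ell\big(\bar\varphi\cup(c-x_\ell\cup b)\big),$$
the sum being over the ramified primes. For $\ell\in\Sigma'\setminus\Sigma$ both factors are unramified and the term vanishes. At the conductor of $\psi_i$ the second factor is unramified, with value \eqref{eq:beta} at $\Fr_{\psi_i}$. By the formula for the tame symbol, its cup product with $\bar\psi_i$ has this value as its invariant, up to a universal sign.
\end{proof}

\subsection{Equidistribution}
The point of the next lemma is that the number of functionals $\lambda$ is not restricted.

\begin{lemma}\label{lem:cheb}
Let $f:\Omega\to[0,1]$ depend only on the type and on the values $\beta_{a_i,\lambda}$, where $i=1,\dots,\rho$ and $\lambda$ is arbitrary. Suppose that $\rho$, $\#\bar R$ and the order of $\xi$ are at most $D$. Let $Q$ be at least the product of the primes in $\Sigma'$, and let $\eps,c_0>0$. There is $\kappa=\kappa(D,\eps,c_0)$ such that for $x\geq Q^\kappa$,
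$$\sum_{\psi}f(\Fr_\psi)\leq3\Li(x)\int_\Omega f,$$
where $\psi$ runs over the elements of $\YY_\xi$ unramified at $\Sigma'$ with conductor at most $x$. If no quadratic Dirichlet $L$-function unramified outside $\Sigma'$ vanishes on $[1-c_0/\log Q,1)$, then the sum equals $\Li(x)\int_\Omega f$ with relative error at most $\eps$.
\end{lemma}
\begin{proof}
We use the theorem of Thorner--Zaman \cite[Theorem 1.4]{TZ} in the following form. Let $K'/K_0$ be abelian, with $K_0$ of bounded degree. Suppose that the discriminant of $K_0$ and the norms of the conductors of all characters of $K'/K_0$ are $Q^{O(1)}$. Then for $x\geq Q^\kappa$, the number of primes of $K_0$ of norm at most $x$ with a given Frobenius is
$$\frac{\Li(x)-\theta\Li(x^{\beta_1})}{[K':K_0]}\,(1+o_{\kappa\to\infty}(1)).$$
Here $|\theta|\leq1$, and $\theta=0$ unless a real character of $K'/K_0$ has an exceptional zero $\beta_1$. By class field theory $[K':K_0]\leq Q^{O(1)}$, so primes of higher degree or above $\Sigma'$ are negligible. The zero $\beta_1$ is a zero of the zeta function of an at most quadratic extension of $K_0$. If all fields are unramified outside $\Sigma'$, then Stark's descent of exceptional zeroes to quadratic subfields \cite[Lemma 8]{St} shows that the last hypothesis of the lemma implies $1-\beta_1\gg1/\log Q$. The secondary term is then negligible.

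Let $K$ be the extension of $F$ cut out by $a_1,\dots,a_\rho$. It is Galois over $\Q$, of bounded degree, and unramified outside $\Sigma'$. Let $g\in\Gal(K/\Q(\xi))$ be orderly, with fixed field $K_0$. On $G_{K_0}$ each $a_i$ is a coboundary $dx_i$. So on the elements above $g$, the function \eqref{eq:beta} agrees with the \emph{homomorphism} $c-x_i\cup b:G_{K_0}\to L$. All these homomorphisms, the Kummer characters defining the type, and $K$ together cut out an abelian extension $K'/K_0$. It has bounded exponent and is unramified outside $\Sigma'$, so its conductors are $Q^{O(1)}$. Above $g$, the function $f$ factors through $\Gal(K'/K_0)$.

Apply the displayed formula to the degree one primes of $K_0$ with Frobenius $g$ in $K$, give them the weight $\#\langle g\rangle/[K:\Q(\xi)]$, and sum over $g$. Each degree one prime of $\Q(\xi)$ with orderly Frobenius receives total weight one, and the lemma follows.
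\end{proof}

\section{Vanishing of Selmer Groups}
We now combine the previous sections to count twists with $\Sel(\chi)=0$. All Selmer matrices in this section are taken with the local conditions (f).

\subsection{Twisting by One Large Prime}

\begin{theorem}\label{thm:oneprime}
Suppose that $d$ is not a power of two. Then there are $\gg X(\log X)^{\sigma_0(d)-2}$ characters $\chi\in\KK_d(X)$ with $\Sel(\chi)=0$, which have conductor prime to $Np$ and are even if $p$ is odd.
\end{theorem}
\begin{proof}
Let $\delta>0$ be small and put $Q=8NpX^\delta$. By the Landau--Page theorem there is an absolute $c_0>0$ such that at most one primitive quadratic character of conductor $\leq Q$ has a zero in $[1-c_0/\log Q,1)$. For large $X$ its conductor has a prime factor $\ell_1\nmid Np$. Put $\ell_1=1$ if there is no such character.

Let $\chi_0\in\KK_d(X^\delta)$ be even, with conductor $n$ prime to $Nd\ell_1$. The prime-to-$p$ part $\eta$ of $\chi_0$ satisfies \eqref{eq:star}. We apply Section \ref{sec:orderly} with $\xi=\zeta$, $R=\Oo$, and $\Sigma$ consisting of $\infty$ and the primes dividing $Npn$. Note that $\vol(\Omega)\gg1$, since $F$ has bounded degree.

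Let $\Omega'\subset\Omega$ be the set of elements of a given type. Choose $\psi_0\in\YY_\zeta$ of that type, and take $\Psi=\chi_0\psi_0$. By Proposition \ref{prop:variation}(a), for every $\psi\in\YY_\zeta$ of the same type, $\chi_0\psi$ has a Selmer matrix $\pi A'_\psi\in M_h(\Oo)$ with
$$\lambda(A'_\psi a)=\mathrm{const}(a,\lambda)+\beta_{a,\lambda}(\Fr_\psi)\qquad(a\in\F^h,\ \lambda:\F^h\to\F).$$
If $\Sel(\chi_0\psi)\neq0$, then $A'_\psi\bmod\pi$ kills a line in $\F^h$. For fixed $a\neq0$, the condition $A'_\psi a=0$ confines $\Fr_\psi$ to a subset of $\Omega'$. By Proposition \ref{prop:variation}(b) and Lemma \ref{lem:group}(d), this subset has relative measure at most $(q/p)q^{-h}$. Summing over the lines gives at most
$$\frac{q}{p(q-1)}\leq\frac23,$$
because $q\geq4$ when $p=2$. We apply the second part of Lemma \ref{lem:cheb} with $\eps=1/100$ and $x=X/n$, for each type and each line, and also to $f=1$. This is allowed once $\delta$ is small in terms of $d$. We find that at least a quarter of all $\psi$, and hence $\gg X/(n\log X)$ characters $\psi$ with $X^\delta<\cond\psi\leq X/n$, satisfy $\Sel(\chi_0\psi)=0$.

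The products $\chi_0\psi$ are distinct elements of $\KK_d(X)$, so it remains to see that $\sum_{\chi_0}1/n\gg(\log X)^{\sigma_0(d)-1}$. The number of characters with $\chi^d=1$ and squarefree conductor $n$ prime to $d$ is multiplicative in $n$. Its value $(\ell-1,d)-1$ at primes has mean $\sigma_0(d)-1$, which gives the bound for these characters as in \cite[Corollary 5.8]{KN}. Omitting boundedly many primes costs a bounded factor, uniformly in those primes. Finally, multiplying by characters of bounded conductor makes the order exactly $d$ and the parity even.
\end{proof}

\subsection{Twisting in Boxes}\label{sec:boxes}
For the rest of this section, fix a character $\eta_0$ with $\eta_0^d=1$ whose prime-to-$p$ part $\eta$ has order $d'$ and satisfies \eqref{eq:star}. Put $\xi=\zeta^e$ and $z=\xi-1$.

Let $\theta$ be the product of $\eta_0$ with a character of order dividing $p^m$, and suppose that $\Sigma$ contains the primes dividing $\cond\theta$. A \emph{box} is a product $Z=Z_1\times\dots\times Z_k$ of finite subsets of $\YY_\zeta$, such that each $Z_i$ has constant type and all conductors involved are distinct and outside $\Sigma$. We identify a point of $Z$ with the product $\chi$ of its coordinates. Let $\varphi$ be a product of elements of $\YY_\xi$ unramified at $\Sigma$ and at the primes of the box. The characters $\theta\chi\varphi$ for $\chi\in Z$ form a family $\Psi$ over $R_Z$. For $\psi\in Z_i$ there is an inertia element $\tau_\psi$ at its conductor with
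\begin{equation}\label{eq:tau}
\Psi(\tau_\psi)=1+\pi1_\psi,\qquad\Psi(\tau_\psi)^{-1}=1+\bar\pi1_\psi.
\end{equation}
Call $Z$ \emph{flat} for $\varphi$ if this family has a Selmer matrix congruent modulo $zR_Z$ to a matrix over $\Oo$. By Proposition \ref{prop:variation}(a), this depends only on the type of $\varphi$.

\begin{proposition}\label{prop:box}
For every $\eps>0$ there are $k,B,\kappa$, depending only on $\eps$ and $d$, with the following property. Let $Z$ be a box with $k$ factors of size $B$, and let $\varphi$ be as above. Let $\YY'$ be the set of elements of $\YY_\xi$ of a given type which are unramified at $\Sigma$ and at the box, and let $\Omega'\subset\Omega$ correspond to this type. Suppose that $Z$ is flat for $\varphi\psi$, $\psi\in\YY'$. If $Q$ is at least the product of the primes in $\Sigma$ and in the box, then for $x\geq Q^\kappa$,
$$\#\{(\chi,\psi)\in Z\times\YY':\cond\psi\leq x,\ \Sel(\theta\chi\varphi\psi)\neq0\}\leq\eps\,|Z|\vol(\Omega')\Li(x).$$
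\end{proposition}
\begin{proof}
Put $R=R_Z$ and $\bar R=R/z$. By flatness, the Smith normal form and Proposition \ref{prop:variation}(a), the family attached to $\varphi\psi$ has a Selmer matrix
$$A_\psi=A_0+zA'_\psi\in M_h(R),\qquad A_0=\diag(\pi I_{h_1},0_{h_2}),$$
where $h_1=0$ if $e=1$, and where
\begin{equation}\label{eq:frob}
\lambda(A'_\psi a)=\mathrm{const}(a,\lambda)+\beta_{a,\lambda}(\Fr_\psi).
\end{equation}
Here $a\in\ker(A_0\bmod z)$, and $\lambda$ is a functional on $\operatorname{coker}(A_0\bmod z)=(R/\pi)^{h_1}\oplus\bar R^{h_2}$. The $h$ rows define such functionals, hence classes $b_1,\dots,b_h$, whose reductions modulo $\mm$ are linearly independent in $H^1(\Q,M^*)$.

\emph{Step 1: bounding the corank.} Let $\bar A_\psi$ be the lower right $h_2\times h_2$ block of $A'_\psi$ modulo $\mm$, and let $\rho(\psi)$ be its corank. If $\rho(\psi)=0$, then $\det A_\psi$ vanishes nowhere on $Z$. By Lemma \ref{lem:group}(d), a given non-zero vector is killed by $\bar A_\psi$ on a subset of $\Omega'$ of relative measure at most $q^{1-h_2}$. Lemma \ref{lem:cheb} gives
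$$\sum_{\cond\psi\leq x}q^{\rho(\psi)}\leq3(q+1)\vol(\Omega')\Li(x).$$
So those $\psi$ with $\rho(\psi)$ above a bound depending only on $\eps$ and $d$ contribute at most half of the allowed total. It remains to treat those with $\rho(\psi)=\rho$, for a fixed $\rho\geq1$.

\emph{Step 2: frames.} Call the first $h-\rho$ rows and columns \emph{pivotal}. A \emph{frame} is a matrix $\ba\in M_{h\times\rho}(\bar R)$ whose last $\rho$ rows form the identity, and whose first $h_1$ rows have the form $(z/\pi)\ba'$ with $\ba'$ over $R/\pi$. Its columns lie in $\ker(A_0\bmod z)$. The number of frames is the order of
$$\mathcal P:=M_{h_1\times\rho}(R/\pi)\oplus M_{(h_2-\rho)\times\rho}(\bar R).$$
Let $H\subset H^1(\Q,M)$ be spanned by the reductions of the columns. Call $\ba$ \emph{independent} if the reductions of the pivotal $b_i$ are linearly independent modulo $H^\dagger$. Consider
\begin{equation}\label{eq:frame}
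\binom{\ba'}{0}+A'_\psi\ba\ \in\ \operatorname{coker}(A_0\bmod z)^\rho=\mathcal P\oplus M_\rho(\bar R).
\end{equation}
By \eqref{eq:frob}, this is the value at $\Fr_\psi$ of a function on $\Omega'$. Define $f_\ba$ to be $\sing(S)$ where this function equals $(0,S)$, and zero elsewhere. We claim that for independent $\ba$,
\begin{equation}\label{eq:integral}
\int f_\ba\leq\frac{\vol(\Omega')}{|\mathcal P|}\big(O_\rho(1/k)+o_{B\to\infty}(1)\big).
\end{equation}

Evaluate the columns of $\ba$ and the pivotal $b_i$ on $G_F$. The resulting map to the sum of their coefficient modules is surjective modulo $\mm$, by Lemma \ref{lem:group}(b). Its image is stable under the $\tau_\psi$, which act through a $p$-group. By \eqref{eq:tau}, the coinvariants of the target under this group are its reduction modulo $\mm$. So the map is surjective by Nakayama's lemma. The same argument applies to $b_1,\dots,b_h$.

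By Proposition \ref{prop:variation}(b), the distribution of \eqref{eq:frame} is invariant under translation by the matrices $(\omega_{\ba,b_i}(\sigma,\tau))_i$. Let $G'\leq G_F$ be the common kernel of the pivotal $b_i$. Taking $\sigma\in G'$ and $\tau$ arbitrary, we see that the pivotal parts of these translations generate $\mathcal P$. Hence the pivotal part of \eqref{eq:frame} vanishes with probability $1/|\mathcal P|$. Conditionally on this, $S$ is invariant under the group $W$ generated by the translations with $\sigma,\tau\in G'$. These have the form $w_1-w_2$, with
$$w_1=\big(\langle\ba(\sigma),b_i(\tau)\rangle\big)_{i>h-\rho},\qquad w_2=\big(\langle\ba(\tau),b_i(\sigma)\rangle\big)_{i>h-\rho}.$$
Let the group ring element $\prod_{i\leq j}(\tau_{\psi_i}-1)$, with $\psi_i\in Z_i$, act on $\sigma$ by conjugation. By \eqref{eq:tau}, this turns $w_1-w_2$ into $(\pi^jw_1-\bar\pi^jw_2)\prod_{i\leq j}1_{\psi_i}$. This gives condition (a) in the definition of ampleness. By the two surjectivity statements, every non-zero combination of the reduced columns maps $G'$ onto $M$, and every non-zero combination of the reduced non-pivotal $b_i$ maps $G'$ onto $M^*$. Condition (b) follows directly if $e=2$, and from Lemma \ref{lem:group}(c) if $e=1$. So $W$ is ample, and Lemma \ref{lem:random} proves \eqref{eq:integral}.

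\emph{Step 3: existence of frames.} Suppose that $\rho(\psi)=\rho$ and that the pivotal minor of $\bar A_\psi$ is invertible. Divide the first $h_1$ rows of $A_\psi$ by $\pi$ and the others by $z$. The result is a matrix over $R$ with invertible pivotal block. So there is a unique $\ba\in M_{h\times\rho}(R)$, with last rows the identity, such that $A_\psi\ba=z\binom0S$ for some $S\in M_\rho(R)$. The functions $\det A_\psi$ and $\det S$ have the same zeroes on $Z$. Modulo $z$ the matrix $\ba$ is a frame, with $H=\ker\bar A_\psi$, and \eqref{eq:frame} equals $(0,S)$. Hence the proportion of $\chi\in Z$ with $\Sel(\theta\chi\varphi\psi)\neq0$ is at most $f_\ba(\Fr_\psi)$.

To arrange invertibility and independence, change bases at random over $\Oo$. Apply random invertible matrices to the last $h_2$ rows and to the last $h_2$ columns, and add random combinations of the last $h_2$ rows to the first $h_1$ rows. This preserves $A_0$. We need the pivotal columns of $\bar A_\psi$ to span a complement of $H$. We also need the span of all pivotal rows to meet both the left kernel of $\bar A_\psi$ and $H^\dagger$ trivially. This span is uniform among the subspaces of codimension $\rho$ which are transverse to the span of the last $h_2$ rows, and every complement of the left kernel is such a subspace. A random linear map to $\F^\rho$ is injective on one given subspace of dimension $\leq\rho$ with probability at least $q^{-\rho^2}$, and on two such subspaces with probability at least $q^{-2\rho^2}$. So for each $\psi$, all requirements hold with probability at least $q^{-3\rho^2}$.

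Now average over the bases, sum over independent frames, and apply Lemma \ref{lem:cheb} to each $f_\ba$. By \eqref{eq:integral}, those $\psi$ with $\rho(\psi)=\rho$ contribute at most
$$3q^{3\rho^2}\big(O_\rho(1/k)+o_{B\to\infty}(1)\big)|Z|\vol(\Omega')\Li(x).$$
We conclude by choosing $k$, then $B$, and then $\kappa$ large.
\end{proof}

\subsection{Counting under a Polynomial Constraint}
Let $\Sigma_0$ be a finite set of places containing $\infty$ and the primes dividing $Np\cond\eta_0$. Let $\XX(X)$ be the group of characters with $\chi^{p^m}=1$ which ramify only at primes $\ell\leq X$ outside $\Sigma_0$.

\begin{theorem}\label{thm:constrained}
Fix $D$ and $\cA$. For large $X$ and every polynomial map $P:\XX(X)\to\cA$ of degree $\leq D$, there are $\gg X(\log X)^{m-1}$ characters $\chi\in\XX(X)\cap\KK_{p^m}(X)$ with $P(\chi)=P(1)$ and $\Sel(\eta_0\chi)=0$. The implied constant is independent of $P$.
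\end{theorem}
\begin{proof}
Let $Y=X^\delta$, with $\delta$ to be chosen last. Consider the Poisson process on the elements of $\XX(X)$ of prime conductor $\ell\in(\ell_0,Y]$, each with intensity $1/\ell$. Its total mass is $m\log\log Y+O(1)$. Let $\chi_0$ be the product of its points and $n$ the product of their conductors. The process is a superposition of $r$ independent copies of one process. So by Lemma \ref{lem:ramsey}, $P(\chi_0)=P(1)$ with probability at least $c_2=c_2(D,\cA)>0$.

Call the process \emph{regular} if the conductors are distinct, $\chi_0$ has order $p^m$, and $n\leq Y^K$. Since $\mathbb E\log n\ll\log Y$, we can choose $\ell_0$ and $K$, independently of $\delta$, so that this has probability at least $1-c_2/2$ for large $X$. A given regular outcome has probability $\asymp1/(n(\log Y)^m)$.

Apply Lemma \ref{lem:top} to $\YY_\xi$ (with the primes of $\Sigma_0$ removed), the map $P(\chi_0\,\cdot)$ and $x=X/n\geq X^{1/2}$. Let $\mathcal T$ be the set of tuples in $\YY_\xi^\nu$ whose conductors are at least $X^{c_1/2}$ and have product at most $X/n$. Put $\mathcal T=\emptyset$ if the process is not regular. With $\chi=\chi_0\psi_1\cdots\psi_\nu$, we get
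\begin{equation}\label{eq:lower}
\mathbb E\big[n\cdot\#\{(\psi_i)\in\mathcal T:\text{distinct conductors},\ P(\chi)=P(1)\}\big]\geq\tfrac12c_1c_2X/\log X.
\end{equation}
We will show that for every $\eps>0$, small $\delta$ and large $X$,
\begin{equation}\label{eq:upper}
\mathbb E\big[n\cdot\#\{(\psi_i)\in\mathcal T:\Sel(\eta_0\chi)\neq0\}\big]\ll\eps X/\log X,
\end{equation}
with a constant independent of $\eps$ and $\delta$. Subtracting \eqref{eq:upper} from \eqref{eq:lower} gives $\gg(\log Y)^mX/\log X$ pairs $(\chi_0,(\psi_i))$ with the required properties. Each $\chi$ arises at most $\nu!$ times, so this proves the theorem.

Fix $\psi_1,\dots,\psi_{\nu-1}$. Let $\varphi$ be their product and $n'$ the product of their conductors. As $\sum1/n'\ll1$, it suffices to bound their contribution to \eqref{eq:upper} by $O(\eps X/(n'\log X))$. For each $\chi_0$ the trivial bound is $O(X/(n'\log X))$, so events of probability $o(1)$ can be ignored.

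Take $k,B,\kappa$ from Proposition \ref{prop:box}. Divide the range $\frac12\log\log Y<\log\log\ell\leq\log\log Y$ into $k$ equal parts. With probability $1-o(1)$, the process has $O(\log\log X)$ points, including a point of $\YY_\zeta$ in each part. Remove one such point at random from each part and condition on the remaining points, with product $\chi_1$. The removed points are then independent, with laws proportional to $1/\ell$. Put $\theta=\eta_0\chi_1$, and let $\Sigma$ be $\Sigma_0$ together with the primes dividing $\cond\chi_1$. We may assume that $\cond\chi_1\leq Y^K$.

There are $(\log X)^{O(1)}$ types. So the possible values of each removed point, other than those ramified in $\Sigma$, can be partitioned into $(\log X)^{O(1)}$ cells. We do this so that each cell has constant type and distinct conductors, which differ by a factor of at most $2^{1/k}$. With probability $1-o(1)$, all removed points lie in cells with at least $\exp((\log X)^{1/4})$ elements. Condition on these cells, and let $Z^*$ be their product. On $Z^*$, both $n$ and the probability weights vary by a factor of at most $2$. Let $x$ be the maximum of $X/(nn')$ on $Z^*$. We may assume $x\geq X^{c_1/2}$.

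Fix the type of $\psi_\nu$. The corresponding family over $R_{Z^*}$ has a Selmer matrix $A$ of size $h\ll|\Sigma|\ll\log\log X$. Colour each point of $Z^*$ by the value of $A$ modulo $\pi^{k+e}$. This uses $\exp(O((\log\log X)^2))$ colours, and every monochromatic sub-box is flat. By a theorem of Erd\H{o}s \cite{Er}, a subset of a product of $k$ sets of size at least $T$ contains a sub-box of side $B$ once its density exceeds $C_{k,B}T^{-1/B^{k-1}}$. Removing sub-boxes greedily, we cover all but a proportion $o(1)$ of $Z^*$ by disjoint flat boxes of side $B$.

For each of these boxes we may take $Q\ll Y^{K+kB}$, so that $x\geq Q^\kappa$ for small $\delta$. Apply Proposition \ref{prop:box}, bound the uncovered points trivially, and sum over the types of $\psi_\nu$. The conditional expectation of the number of admissible $\psi_\nu$ with $\Sel(\eta_0\chi)\neq0$ is then $\ll(\eps+o(1))\Li(x)$. Multiplying by $n$ gives the required bound.
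\end{proof}

\section{Applications to Central $L$-values}
It remains to pass from Selmer groups to $L$-values. We first do this for individual characters using main conjectures, and then in families using only Kato's Euler system.

\subsection{Converse Theorems for Twists}
We use the following case of \cite[Theorem 3]{Wa}, specialized to weight two. See \cite[Section 3]{BCS} for a discussion of the hypotheses.

\begin{theorem}[Wan]\label{thm:wan}
Let $p\geq5$ be a prime of good ordinary reduction for $E$. Let $F$ be a totally real field of even degree and discriminant prime to $Np$. Let $F'/F$ be a CM extension, ramified at some finite prime, in which all primes dividing $Np\operatorname{disc}(F)$ split. Assume that:
\begin{itemize}
\item[(a)] $E[p]$ is absolutely irreducible over $F'$ and over $F(\mu_p)$;
\item[(b)] $E[p]|_{G_F}$ has a minimal modular lift;
\item[(c)] at no prime of $F$ is $E[p]$ absolutely irreducible under the decomposition group and absolutely reducible under the inertia group.
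\end{itemize}
Then the $p$-adic $L$-function of $E/F'$, in the cyclotomic and anticyclotomic variables, divides the characteristic ideal of the dual of the ordinary Selmer group.
\end{theorem}

\begin{proposition}\label{prop:converse}
Suppose that $E$ has complex multiplication, or that $p\geq5$ is good ordinary and $\chi$ is even with conductor prime to $Np$. Then $\Sel(\chi)=0$ implies $L(E,\chi,1)\neq0$.
\end{proposition}
\begin{proof}
The values $L(E,\chi,1)$ and $L(E,\bar\chi,1)$ are complex conjugates, so we need not distinguish them. For a CM newform of even weight on $\Gamma_1$ and any prime $p$, vanishing of the central Bloch--Kato Selmer group implies non-vanishing of the central value \cite[Theorem 3.1]{BT1}. This settles the first case.

In the second case, let $F$ be the compositum of the field cut out by $\chi$ with a real quadratic field, unramified at $p$, in which the primes dividing $N$ are inert. Let $F'$ be its compositum with an imaginary quadratic field in which the primes dividing $Np\operatorname{disc}(F)$ split. We check the hypotheses of Theorem \ref{thm:wan}.

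The field $F'$ is unramified at $Np$, hence linearly disjoint from $\Q(E[p])$. If $E[p]$ were absolutely reducible over $\Q(\mu_p)$, it would be induced from the quadratic subfield. An inertia element at $p$ whose cyclotomic character is a primitive root $g$ would then have trace zero. But its trace is $1+g\neq0$. This proves (a). A minimal modular lift exists over $\Q$ \cite{Di}. Its base change is minimal, because $F$ is unramified at $Np$, which proves (b). A local representation as in (c) would be induced from the unramified quadratic extension of $\Q_\ell$ for some $\ell|N$. The completions of $F$ at $\ell$ contain that field, which proves (c).

Specialize Wan's divisibility to the cyclotomic line, by Fitting ideals and the control theorem as in \cite[Section 3]{SU}. Let $\Lambda$ be the cyclotomic Iwasawa algebra with sufficiently large coefficients. Since $F'/\Q$ is abelian and unramified at $p$, both sides factor over the characters $\theta$ of $\Gal(F'/\Q)$. We obtain
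$$\prod_\theta L_p(E\otimes\theta)\ \Big|\ \prod_\theta f_\theta\quad\text{in }\Lambda[1/p],$$
where $f_\theta$ is the characteristic power series of the dual Selmer group of $E\otimes\theta$. By Kato \cite[Theorem 17.4]{Ka}, each $f_\theta$ is non-zero and divides $L_p(E\otimes\theta)$ in $\Lambda[1/p]$. So all these divisibilities are equalities up to units. If $\Sel(\chi)=0$, then Mazur's control theorem \cite{Ma1} shows that the corresponding $f_\theta$ does not vanish at the trivial character. Neither then does $L_p(E\otimes\theta)$, and the interpolation formula gives $L(E,\chi,1)\neq0$.
\end{proof}

\subsection{Horizontal Variation of Kato's Classes}

\begin{proposition}\label{prop:kato}
Suppose that $E$ has no complex multiplication. Let $\eta_0$ be as in Section \ref{sec:boxes}, with $L(E,\eta_0,1)\neq0$. There are $\Sigma_0$, $D$ and $\cA$ with the following property. Let $n$ be squarefree and prime to $\Sigma_0$, and let $\XX$ be the group of even characters modulo $n$ with $\chi^{p^m}=1$. Then there is a polynomial map $P:\XX\to\cA$ of degree $\leq D$ such that
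$$P(\chi)=P(1)\ \text{ and }\ \Sel(\eta_0\chi)=0\quad\Longrightarrow\quad L(E,\eta_0\chi,1)\neq0.$$
\end{proposition}

Let $T=T_pE\otimes\Oo(\eta_0)$, and let $\Lambda=\Oo[[t]]$ be the cyclotomic Iwasawa algebra with its tautological Galois action. Let $G_n$ be the maximal $p$-quotient of $(\Z/n)^\times/\pm1$. We use the following two results.
\begin{itemize}
\item[(K)] There are a finite set $\Sigma_0$ and an Euler system for $T$ with classes $\bz_n\in H^1(\Q,T\otimes\Lambda[G_n])$, for $n$ prime to $\Sigma_0$, unramified outside $\Sigma_0$ and $n$. The specialization of $\bz_n$ at $t=0$ and a character $\chi$ of $G_n$ lies in $H^1_f$ exactly when $L(E,\eta_0\chi,1)=0$. See \cite[Theorems 6.6 and 9.7, Proposition 8.12, Example 13.3]{Ka}, and \cite[Section 2.4]{Ru} for twisting.
\item[(R)] Consider an Euler system for a representation $V$ which is irreducible over $\Q(\mu_{p^\infty})$ and satisfies $\dim V/(\tau-1)V=1$ for some $\tau\in G_{\Q(\mu_{p^\infty})}$. Then the characteristic ideal of the everywhere locally trivial part of the Iwasawa $H^2$ divides the index of the $\Lambda$-adic class, up to a power of $p$ \cite[Theorem 2.3.4]{Ru}.
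\end{itemize}
By Serre's open image theorem, (R) applies to all Dirichlet twists of $V_pE$. The unspecified power of $p$ in (R) is the main obstacle. We circumvent it by approximating the trivial character with auxiliary twists whose $\mu$-invariant is very small.

\begin{proof}[Proof of Proposition \ref{prop:kato}]
Let $\Sigma$ consist of $\Sigma_0$ and the primes dividing $n$. We use the local conditions (rel). Let $A$ be a Selmer matrix over $\Lambda[G_n]$, of size $h\times(h+1)$, and let $\Delta$ be the vector of its signed maximal minors. After multiplication by $2$, the class $\bz_n$ satisfies the condition at $\infty$, and gives a vector $\bz\in\ker A$.

Let $h_0$ be the dimension of the cokernel of $A$ over $\F((t))$. It is independent of $n$. Indeed, a prime $\ell|n$ is finitely decomposed in the cyclotomic tower, so its local contribution is acyclic over $\F((t))$. Normalize valuations by $v(\pi)=1$. Fix a root of unity $\xi$ of $p$-power order greater than $p^m$ such that $z=\xi-1$ satisfies $h_0v(z)\leq\frac12$. Put $\Lambda'=\Oo[\xi][[t]]$, and let $v$ also denote the Gauss valuation on $\Lambda'$ and its fraction field.

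\emph{Step 1: divisibility.} Let $\chi$ be a character of $G_n$ with values in $\langle\xi\rangle$ and $\Delta(\chi)\neq0$. Then $\bz(\chi)=u_\chi\Delta(\chi)$ for some $u_\chi$ in the fraction field of $\Lambda'$. The greatest common divisor of the entries of $\Delta(\chi)$ generates the characteristic ideal of $H^2$, and that of the entries of $\bz(\chi)$ is its index. We compare these in $\Lambda'[1/p]$, applying (R) to the twist of the Euler system by $\chi$. It remains to account for the local groups $H^2(\Q_\ell,T\otimes\Lambda'(\chi))$.

If $\ell|\cond\chi$, this group is killed by a power of $p$. For the other $\ell|n$, its characteristic ideal is generated by the Euler factor which occurs in $\bz(\chi)$ through the norm relations. For $\ell\in\Sigma_0$ there are only finitely many possibilities for the group. None of their characteristic power series vanishes at $t=0$, because $E$ has finite torsion over local fields. So after multiplying the Euler system by a fixed element of $\Lambda'$ with non-zero constant term, we have
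\begin{equation}\label{eq:u}
u_\chi\in\Lambda'[1/p]\quad\text{for all such $n$ and $\chi$.}
\end{equation}

\emph{Step 2: auxiliary twists.} We claim that for every $s$ there are $\psi_1,\dots,\psi_s\in\YY_\xi$, of trivial type and with distinct conductors, with the following property. For each non-empty $I$, some maximal minor of the Selmer matrix of $T\otimes\Lambda'(\psi_I)$ has valuation at most $\frac12$.

Apply Proposition \ref{prop:variation} to $T\otimes\Lambda'$, so that $\bar R=L=\F[[t]]$. The classes $a$ and the functionals $\lambda$ form free modules of ranks $h_0+1$ and $h_0$. In terms of bases we get a continuous matrix-valued function $\beta$ on the set $\Omega_0$ of orderly elements of trivial type. This set is open, and it is non-empty since it contains large $p$-power powers of any element of $\Omega$. Over the discrete valuation ring $\Lambda'_{(z)}$, the non-unit elementary divisors of $A(1)$ are divisible by $\pi$, hence by $z^2$. So if $\sum_{i\in I}\beta(\Fr_{\psi_i})$ has rank $h_0$, then the twisted matrix has a maximal minor of valuation $h_0v(z)$. Having rank $h_0$ is an open condition on $\Omega_0^s$. By the Chebotarev Density Theorem, it suffices to show that it is dense for each $I$.

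Let $W$ be the closed group of matrices generated by the $\omega(\sigma,\tau)$. By Proposition \ref{prop:variation}(b), it is enough to show that matrices of rank $h_0$ are dense in every coset of $W$. Choose an element of $G_{\Q(\xi)}$ which acts trivially on $M$ and by some $\gamma\neq1$ on $\F[[t]]$. Conjugating $\sigma$ by it, or by its inverse, replaces $\omega(\sigma,\tau)$ with
$$\gamma^{\pm1}\langle a(\sigma),b_\lambda(\tau)\rangle-\gamma^{\mp1}\langle a(\tau),b_\lambda(\sigma)\rangle.$$
So $W$ is a finite free module over $\F_p[[y]]$, where $y=\gamma+\gamma^{-1}-2\neq0$. Moreover, if $W$ vanished on a pair of non-zero $a,\lambda$, then $\langle a(\sigma),b_\lambda(\tau)\rangle$ would vanish identically. Here $b_\lambda\neq0$, because the groups $H^2(U_v)$ are finite. After dividing $a$ and $b_\lambda$ by powers of $t$, their reductions are non-zero, which contradicts Lemma \ref{lem:group}(b). Now if a matrix in the coset has rank less than $h_0$, take non-zero $a,\lambda$ in its right and left kernels and $w\in W$ with $w(a,\lambda)\neq0$. Adding $y^jw$ for large $j$ increases the rank. So some maximal minor is a non-zero polynomial function on the coset, and its non-vanishing locus is dense. This proves the claim.

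\emph{Step 3: differences.} Lift $A$ to the family in which $G_n$ is enlarged by the group cut out by $\psi_1,\dots,\psi_s$. The Euler factors at the new primes are units, as these primes are orderly. Dividing by them, we also lift $\bz$. Let $\psi=\psi_I$ with $I\neq\emptyset$, and choose a coordinate $i$ with $v(\Delta_i(\psi))\leq\frac12$. For $\chi\in\XX$ we have $\Delta_i(\chi\psi)\equiv\Delta_i(\psi)\bmod\pi$. So $\Delta_i(\chi\psi)\neq0$, and \eqref{eq:u} applies to $u_{\chi\psi}=\bz_i(\chi\psi)/\Delta_i(\chi\psi)$.

Consider the functions on $\XX$, with values in the completed fraction field of $\Lambda'$, whose $j$-fold differences have valuation at least $j/2$ for all $j\geq0$. By the Leibniz rule they form a ring, which is closed under limits. The $j$-fold differences of a measure are divisible by $\pi^j$. So this ring contains $\bz_i(\chi\psi)$ and $1-\Delta_i(\chi\psi)/\Delta_i(\psi)$. The latter function has values of valuation at least $\frac12$, so by the geometric series the ring contains $\Delta_i(\psi)u_{\chi\psi}$. Therefore
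\begin{equation}\label{eq:diff}
\text{all $j$-fold differences of $\chi\mapsto u_{\chi\psi}$ have valuation at least $(j-1)/2$.}
\end{equation}
By \eqref{eq:u} and the case $j=0$, all $u_{\chi\psi}$ lie in the compact set $\pi^{-1}\Lambda'$.

\emph{Step 4: removing the auxiliary twist.} Modulo the $j$th power of the maximal ideal of $\Lambda'[G_n]$, the specialization of $(\bz,\Delta)$ at $\psi$ is a polynomial map in $\psi$ of degree less than $j$. Its target is a finite group which does not depend on the $\psi_i$. By Lemma \ref{lem:ramsey}, if $s$ is large, some $\psi_I$ with $I\neq\emptyset$ gives the same value as the trivial character. Let $j\to\infty$, and pass to a subsequence along which all $u_{\chi\psi_I}$ converge. Let $U(\chi)\in\pi^{-1}\Oo[\xi]$ be the value of the limit at $t=0$. Then $U$ satisfies the bounds \eqref{eq:diff}, and
\begin{equation}\label{eq:U}
\bz(\chi)|_{t=0}=U(\chi)\,\Delta(\chi)|_{t=0},\qquad\chi\in\XX.
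\end{equation}

At $\chi=1$, the left-hand side is a fixed non-zero class multiplied by the Euler factors at the primes $\ell|n$. The Euler factor at $\ell$ generates the Fitting ideal of $H^2(\Q_\ell,T)$, and the global $H^2$ surjects onto the sum of these groups. So the product of the Euler factors also divides $\Delta(1)|_{t=0}$. Hence $v(U(1))\leq C$ for an integer $C\geq0$ independent of $n$. Let $P$ be the reduction of $U$ in $\cA=\pi^{-1}\Oo[\xi]/\pi^{C+1}\Oo[\xi]$. By \eqref{eq:diff}, it has degree at most $2C+2$.

Suppose that $P(\chi)=P(1)$ and $\Sel(\eta_0\chi)=0$. Then $U(\chi)\neq0$. The group $H^2$ for the conditions (f) is finite, hence so is that for (rel), and so $\Delta(\chi)|_{t=0}\neq0$. By \eqref{eq:U}, Kato's class is non-zero. It cannot lie in $\Sel(\eta_0\chi)=0$, and (K) gives $L(E,\eta_0\chi,1)\neq0$.
\end{proof}

\subsection{Proofs of Main Results}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
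If $d$ is not a power of two, this is Theorem \ref{thm:oneprime}. If $d=2^m$, apply Theorem \ref{thm:constrained} with $\eta_0=1$ and $P$ constant, noting that $\sigma_0(d)-2=m-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
For even $d$, a suitable quadratic $\eta_1$ exists by \cite{FH}. If $E$ has complex multiplication, Theorem \ref{thm:selmer} and Proposition \ref{prop:converse} give a bound at least as strong. So assume that it does not.

We first adjust $\eta_1$. By \cite[Theorem 5.9]{KN}, a newform of weight two with non-zero central value has non-vanishing twists of any given prime power order, with conductor prime to any given integer, provided that the corresponding orderly primes have positive density. For $E\otimes\eta_1$ and the order $p^m$, this proviso holds by Lemma \ref{lem:group}(a). After that first twist, it holds successively for each prime power exactly dividing $d'$, by \cite[Corollary 4.15]{KN}. We obtain a character of order $d$ and conductor prime to $Nd\cond\eta_1$, whose product $\eta_0$ with $\eta_1$ satisfies $L(E,\eta_0,1)\neq0$. The prime-to-$p$ part of $\eta_0$ has order $d'$ and satisfies \eqref{eq:star}.

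Apply Proposition \ref{prop:kato} with $n$ the product of the primes up to $X$ outside $\Sigma_0$. For odd $p$ this gives a polynomial map $P$ on $\XX(X)$. For $p=2$, fix an odd quadratic character $\chi_*$ of prime conductor outside $\Sigma_0$. Let $i(\chi)\in\Z/2$ be the parity of $\chi$, and replace $P$ by the polynomial map $\chi\mapsto(P(\chi\chi_*^{i(\chi)}),i(\chi))$. Theorem \ref{thm:constrained} now gives $\gg X(\log X)^{m-1}$ characters $\chi$ with $L(E,\eta_0\chi,1)\neq0$. Each $\eta_0\chi$ lies in $\KK_d(X\cond\eta_0)$, and rescaling $X$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Case (i) follows from Theorem \ref{thm:oneprime} and Proposition \ref{prop:converse}. Case (ii) follows from Theorem \ref{thm:selmer} and the same proposition. Case (iii) is Theorem \ref{thm:seed} with $d=p^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:most}]
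The module $E[p]$ is irreducible for all large $p$ \cite{Ma2}. If $E$ has no complex multiplication, the good ordinary primes have density one \cite{Se}. So for every $E$, case (i) or (ii) of Theorem \ref{thm:main} applies to a set of primes of density one. Almost every integer has a prime factor in such a set.
\end{proof}

\end{document}
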